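# Irregular surfaces and the unpolarised Shafarevich conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a number field and $S$ a finite set of places. We prove that only finitely many minimal irregular surfaces of general type with given second Betti number have a smooth proper model over $\mathcal O_{K,S}$. The model may be an algebraic space and need carry no polarisation. We prove the same, up to geometric isomorphism, for irregular elliptic surfaces of Kodaira dimension one with a section. Both results follow from a structure theorem, valid in every dimension, which we obtain by running the method of Lawrence and Venkatesh on non-integral points and with no hypothesis on monodromy.

## 1. Introduction

Let $K$ be a number field and $S$ a finite set of places of $K$. The Shafarevich conjecture for a class of varieties predicts that only finitely many of its members have good reduction outside $S$. Beyond dimension one, it is customary to require that a polarisation of fixed degree extends to an ample bundle on the model, so that the varieties in question become integral points on a moduli space. We make no such requirement.

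**Definition 1.1.** A smooth projective variety over $K$ has *good reduction outside $S$* if it is the generic fibre of a smooth proper algebraic space over $\mathcal O_{K,S}$.

A surface $X$ is *irregular* if $q(X)=h^1(X,\mathcal O_X)>0$.

**Theorem A.** *Fix $K$, $S$ and an integer $b$. Consider the geometrically minimal irregular surfaces $X/K$ with $b_2(X)\le b$ and good reduction outside $S$.*

1. *Those of general type fall into finitely many $K$-isomorphism classes.*
2. *Those of Kodaira dimension one whose elliptic fibration has a section over $K$ fall into finitely many $\overline K$-isomorphism classes.*

We deduce this from a statement about arbitrary families mapping to an abelian variety $A$. For a morphism $a\colon Y\to A$, let $d_a\colon A\times Y\to A$ be the map $(z,y)\mapsto z-a(y)$.

**Theorem B.** *Let $\pi\colon X\to Y$ be a smooth projective morphism over $K$, with $Y$ smooth, quasi-projective and geometrically connected, and let $f\colon X\to A$ be a morphism. Suppose that $X_y$ has good reduction outside $S$ for a Zariski-dense set of $y\in Y(K)$. Then, after a finite étale base change on $Y$, every simple perverse constituent of $\mathrm R(f,\pi)_*\mathbb C$ has the form*
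$$d_a^*\mathcal Q\otimes \mathrm{pr}_Y^*U\,[\dim Y]$$
*for a morphism $a\colon Y\to A$, a perverse sheaf $\mathcal Q$ on $A$ and a local system $U$ on $Y$.*

Faltings proved the Shafarevich conjecture for curves and abelian varieties [F1]. For K3 surfaces, André treated the polarised case [An], and the polarisation was later removed by She [She] and Takamatsu [Ta]. Among irregular surfaces of general type, Javanpeykar treated smooth fibrations over curves [Ja], and Lawrence and Sawin treated surfaces in abelian threefolds under a numerical condition [LS]. The closest results to ours are due to Krämer and Maculan, who handle surfaces with $q\ge6$ which embed in their Albanese variety with ample normal bundle [KM1], or more generally have amply generated cotangent bundle [KM2]. All of these results on surfaces of general type concern polarised models.

**Remark 1.2.** The polarisation cannot be recovered by passing to canonical models. In a Lefschetz pencil of surfaces in an abelian threefold, *every* smooth $K$-rational member has a model with at worst nodal fibres over one fixed ring $\mathcal O_{K,S}$. Polarised good reduction asks that the parameter avoid the singular members modulo each prime, whereas Definition 1.1 allows it to meet them to even order. Likewise, if an elliptic surface has a smooth Weierstrass model over $\mathcal O_{K,S}$, then one can apply Faltings' theorem to its curve of $2$-torsion points. Under Definition 1.1 this curve may be singular at any prime.

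### 1.1. Method of proof

**Making the points integral.** Following [LS], we study the cohomology of the fibres twisted by characters of $\pi_1(A)$. We enlarge $Y$ to a variety $Y^+$ on which these local systems are still defined and our points are integral. The family need not extend to $Y^+$, so crystalline cohomology is not available. We use instead the local constancy of $\mathsf D_{\mathrm{pst}}$ in de Rham local systems, in the form extracted by Betts and Stix [BS] from work of Shimizu [Shi].

**Dispensing with big monodromy.** We apply the method of Lawrence and Venkatesh [LV] to the Lie algebra of the monodromy group, whatever it may be. Its simple ideals are automatically independent, and Breuillard's height gap theorem shows that a definite proportion of them have non-constant period map. The conclusion is that Frobenius cannot permute these ideals in long orbits. This forces the projective monodromy to be independent of the character, and Theorem B follows.

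**Controlling the translations.** For surfaces, Theorem B shows that the moduli of $X_y$ depend only on a point of an abelian variety $T$, which records the translations $a$. Faltings' theorem on integral points shows that the surfaces cannot degenerate along a divisor in $T$. We are left with a complete family with constant period map, and Bogomolov's inequality shows that it is isotrivial.

### 1.2. Overview of sections

Section 2 constructs $Y^+$, and Section 3 sets up $p$-adic period maps on it. Section 4 contains the Lawrence–Venkatesh argument. Theorem B is proved in Section 5 and Theorem A in Section 6.

## 2. Preliminaries: twisted cohomology and integral points

### 2.1. Conventions

We fix $K\subset\overline{\mathbb Q}\subset\mathbb C$, and enlarge $K$ and $S$ when convenient. Topological notions refer to complex points. A set of $\overline{\mathbb Q}$-points on a variety is *integral* if it consists of $\mathcal O_{K,S}$-points of some finite type model, for some $K$ and $S$. Integrality is preserved by images, by restriction to closed subvarieties, and by preimages under finite étale maps (Chevalley–Weil and Hermite–Minkowski).

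We use four theorems of Faltings.

- **(F1)** There are finitely many abelian varieties over $K$ of given dimension, with a polarisation of given degree and good reduction outside $S$ [F1].
- **(F2)** A semisimple $\mathbb Q_p$-representation of $G_K$ of given dimension, unramified outside $S$, is determined by its Frobenius traces at a finite set of places independent of the representation [F1].
- **(F3)** An irreducible subvariety of an abelian variety with dense $K$-points is a translate of an abelian subvariety [F3].
- **(F4)** Integral subsets of the complement of an ample divisor in an abelian variety are finite [F2].

### 2.2. Twisted cohomology

Let $\pi$ and $f$ be morphisms as in Theorem B. The fibres of $\pi$ may be disconnected. Put $\Lambda=\pi_1(A)$ and $\Pi(A)=\operatorname{Hom}(\Lambda,\mathbb C^\times)$. For $\chi\in\Pi(A)$, with local system $L_\chi$, put
$$V^i_\chi=\mathrm R^i\pi_*f^*L_\chi .$$
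Let $X_m\to X$ be the pullback of $[m]\colon A\to A$, and let $H^i_m$ be the $i$th relative integral cohomology of $X_m/Y$ modulo torsion. Decomposing under $A[m]$ gives $H^i_m\otimes\mathbb C=\bigoplus_{\chi^m=1}V^i_\chi$.

**Lemma 2.1.**

1. *The ranks of the $V^i_\chi$ are bounded. Over a dense open subset of $\Pi(A)$, they form an algebraic family of representations of $\pi_1(Y)$.*
2. *Given a finite subset of $\pi_1(Y)$, there is a constant $C>1$ such that, for every unitary $\chi$, its elements have norm at most $C$ for some Hermitian metric on the stalk of $V^i_\chi$.*
3. *The eigenvalues on $V^i_\chi$ of a loop around a given boundary divisor of $Y$ lie in a finite set independent of $\chi$.*

*Proof.* The cellular cochains of a fibre, with coefficients in the universal $\mathbb Z[\Lambda]$-local system, form a bounded complex of finite free $\mathbb Z[\Lambda]$-modules. Each element of $\pi_1(Y)$ is represented by an endomorphism of this complex, and specialising at $\chi$ computes $V^i_\chi$. This gives (1). It also gives (2), because the specialised matrices are bounded for unitary $\chi$.

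For (3), restrict to a punctured disc transverse to the divisor, and let $\Psi$ be the nearby cycles on $A$ of $\mathrm R(f,\pi)_*\mathbb C$. The limit of $V^i_\chi$ is $\mathrm H^i(A,\Psi\otimes L_\chi)$, and the monodromy operator of $\Psi$ is killed by a non-zero polynomial. ∎

### 2.3. Admissible families

**Definition 2.2.** An *admissible family* consists of $(\pi,f)$ as above, a smooth connected variety $Y^+$ containing $Y$ as an open subset, and a Zariski-dense set $\Sigma\subset Y(\overline{\mathbb Q})$, such that $\Sigma$ is integral in $Y^+$ and every $H^i_m$ extends to a local system on $Y^+$.

Admissibility survives pullback along a connected finite étale cover of $Y^+$. We refer to this operation as *passing to a cover*.

**Proposition 2.3.** *Under the hypotheses of Theorem B, let $\Sigma$ be the given dense set. After a finite étale base change on $Y$, the family and the preimage of $\Sigma$ are admissible for a suitable $Y^+$.*

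*Proof.* Enlarge $S$ so that $A$ has good reduction. For $y\in\Sigma$, the map $f_y$ extends to the smooth model of $X_y$ by the Néron property. So $X_{m,y}$ has good reduction outside $S$ and $m$, and the Galois representation $H^i_{m,y}\otimes\mathbb Z_2$ is unramified outside $S$ and $2m$.

Choose a normal crossings compactification of $Y$. Every local monodromy element is conjugate into one of finitely many abelian groups generated by boundary loops. By Lemma 2.1(3), only finitely many characters of these groups occur in the $H^i_m$, and we choose $m_0$ so that all of them occur in $H_{m_0}=\bigoplus_iH^i_{m_0}$. Replace $Y$ by a component of the cover trivialising $H_{m_0}/4$. By Hermite–Minkowski, the preimage of $\Sigma$ is defined over a single number field. Local monodromy is now unipotent on $H_{m_0}$, being quasi-unipotent and trivial modulo $4$. It is therefore unipotent on every $H^i_m$.

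Let $\overline Y$ be a strict normal crossings compactification of the new $Y$. Let $Y^+$ be the complement in $\overline Y$ of those boundary components $D$ whose monodromy logarithm $N_D$ is non-zero on some $H^i_m$. All the $H^i_m$ extend to $Y^+$, and finitely many of them detect the components removed.

Spread out these finitely many sheaves together with $\overline Y$. At a place $u$ outside a fixed finite set, let $n_D\ge0$ be the intersection number of $y\in\Sigma$ with $D$. By Abhyankar's lemma, a generator of tame inertia at $u$ acts as $\exp(\sum n_DN_D)$, so $\sum n_DN_D=0$. The monodromy weight filtration is constant on the open cone spanned by the $N_D$ with $n_D>0$ [CK], so each of these $N_D$ vanishes. Hence $y$ is integral in $Y^+$ at $u$. ∎

## 3. Preliminaries: $p$-adic period maps across the boundary

Fix an admissible family defined over $K$, with $\Sigma$ integral outside $S$. Fix $i$ and $m$, and put $H=H^i_m$. Let $\mathfrak g\subset\operatorname{End}H_{\mathbb Q}$ be the Lie algebra of the Zariski closure of the monodromy group. It is semisimple and is a subvariation of Hodge structure of weight $0$ [D1, D2].

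Each simple ideal $\mathfrak s\subset\mathfrak g_{\mathbb C}$ inherits a Hodge decomposition. We call $\mathfrak s$ *active* if it is not purely of type $(0,0)$. The orbit of the Hodge filtration under the connected monodromy group is a flag variety
$$\check D=\prod_{\mathfrak s}\check D_{\mathfrak s},$$
where $\check D_{\mathfrak s}$ is the conjugacy class of the filtration on $\mathfrak s$. This factor has positive dimension exactly when $\mathfrak s$ is active.

Let $v\notin S$ be a place with $K_v=\mathbb Q_p$. For a de Rham representation $W$ of $G_v$, put
$$\mathsf D_v(W)=\mathsf D_{\mathrm{dR}}(W)\otimes\overline K_v\cong\mathsf D_{\mathrm{pst}}(W)\otimes\overline K_v .$$
A fixed Frobenius element of the Weil group acts on this filtered vector space, through the Weil–Deligne representation of $W$, by a linear automorphism $\varphi$. This automorphism is functorial and compatible with tensor products. If $W$ has finite image, it is just the action of Frobenius on $W\otimes\overline K_v$.

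For $y\in Y(K)$, write $\mathfrak g_y$ for the $G_K$-representation obtained by tensoring the stalk of $\mathfrak g$ with $\mathbb Q_p$.

**Lemma 3.1.** *There is a flat subbundle $\mathfrak g_{\mathrm{dR}}\subset\operatorname{End}\mathcal H^i_{\mathrm{dR}}(X_m/Y)$ over $K$ which corresponds to $\mathfrak g_{\mathbb C}$ over $\mathbb C$, and which satisfies $\mathsf D_v(\mathfrak g_y)=\mathfrak g_{\mathrm{dR},y}\otimes\overline K_v$.*

*Proof.* The monodromy group is reductive and preserves a non-degenerate form. So $\mathfrak g$ is the annihilator of the monodromy invariants in the tensor powers $H^{\otimes k}$. By the theorem of the fixed part, these invariants are the image of the cohomology of a smooth compactification of the $k$th fibre power of $X_m/Y$, under restriction and Künneth projection. Define $\mathfrak g_{\mathrm{dR}}$ by the same recipe. The comparison isomorphisms respect pullbacks and Künneth decompositions; see [BS, §3.4] for the $p$-adic case. ∎

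**Proposition 3.2.** *The set $\Sigma$ is covered by finitely many closed polydiscs $\mathbb B\subset(Y^+_{K_v})^{\mathrm{an}}$, each with a base point $y_0\in\Sigma$ and an analytic map $\Phi\colon\mathbb B\to\check D$, with the following properties.*

1. *For $y\in\Sigma\cap\mathbb B$ there is an isomorphism of Lie algebras $\mathsf D_v(\mathfrak g_y)\cong\mathsf D_v(\mathfrak g_{y_0})$ which commutes with $\varphi$ and carries the Hodge filtration to $\Phi(y)$.*
2. *If $Z\subset\check D$ is closed of codimension $>\dim Y$, then $\Sigma\cap\Phi^{-1}(Z)$ is not Zariski-dense in $Y$.*

*Here $\check D$ is formed over $\overline K_v$ from the fibre at $y_0$.*

*Proof.* A $p$-adic local system on a smooth connected rigid variety which is de Rham at one point is de Rham [LZ]. So $H\otimes\mathbb Z_p$ is associated, on all of $Y^+$, with a filtered flat bundle. Over $Y$ this bundle is the relative de Rham cohomology [Sch]. Since $\Sigma$ is relatively compact in $Y^+(K_v)$, we can cover it by finitely many closed polydiscs on which the bundle has a full basis of horizontal sections.

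On such a polydisc, parallel transport between any two $K_v$-points comes from an isomorphism of the $(\varphi,N,G_v)$-modules $\mathsf D_{\mathrm{pst}}$ of the stalks [BS, §3.5]. It preserves the flat subbundle $\mathfrak g_{\mathrm{dR}}$. Let $\Phi$ be the parallel transport of the Hodge filtration to $y_0$.

Choose a $K$-isomorphism $\overline K_v\cong\mathbb C$. At any classical point of $\mathbb B\cap Y$, the $p$-adic and complex period maps based there have the same Taylor series, since they solve the same differential equation. Hence $\Phi$ lands in $\check D$, which proves (1).

For (2) we argue as in [LV, §9]. By the Ax–Schanuel theorem [BT, Theorem 1.1], each local component of the preimage of a subvariety of codimension $>\dim Y$ under the complex period map lies in a proper subvariety of $Y$. The affinoid $\Phi^{-1}(Z)$ has finitely many irreducible components. Comparing Taylor series at one point of each component that meets $Y$ gives the claim. ∎

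## 4. The Lawrence–Venkatesh argument

We keep the admissible family and the degree $i$, but let $m$ vary. Put $\Gamma=\pi_1(Y^+)$ and $V_\chi=V^i_\chi$, and choose $r$ with $\operatorname{rk}\operatorname{End}V_\chi\le r$ for all $\chi$.

For $\chi$ of finite order, the monodromy Lie algebra of $V_\chi$ is semisimple of dimension at most $r$, so its outer automorphism group has bounded order. Since $\Gamma$ has finitely many subgroups of each index, we may pass to a cover and assume that $\Gamma$ acts on all these algebras by inner automorphisms. Then, for every $m$, each simple ideal $\mathfrak s\subset\mathfrak g_{\mathbb C}$ has dimension at most $r$ and is $\Gamma$-stable, and $\Gamma$ acts on it through a dense subgroup of its adjoint group.

**Definition 4.1.** The *support* of $\mathfrak s$ is the set of $\chi$ with $\chi^m=1$ such that $\mathfrak s$ acts non-trivially on $V_\chi$.

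Our aim in this section is the following.

**Proposition 4.2.** *There is an integer $c\ge1$ such that, whenever $m$ is a power of $2$, the support of every simple ideal is stable under $\chi\mapsto\chi^{1+2^ck}$ for all $k\in\mathbb Z$.*

### 4.1. Two lemmas

**Lemma 4.3.** *There is an $\epsilon>0$, independent of $m$, such that in each $\operatorname{Aut}(\mathbb C)$-orbit of simple ideals a proportion at least $\epsilon$ are active.*

*Proof.* Let $F$ be a finite symmetric generating set of $\Gamma$, and let $\mathfrak s$ be defined over a number field $L$. The normalised height of $F$ acting on $\mathfrak s$ is
$$\hat h(F)=\frac1{[L:\mathbb Q]}\sum_w n_w\log^+R_w(F),$$
where $n_w$ is the local degree and $R_w$ the joint spectral radius at the place $w$. The action is strongly irreducible with image not virtually solvable. So the height gap theorem [Br] gives $\hat h(F)\ge\epsilon_r$, for a constant $\epsilon_r>0$ depending only on $r$.

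Finite places contribute nothing, since $\Gamma$ preserves a lattice. An embedding $L\to\mathbb C$ giving an inactive ideal contributes nothing, since the polarisation is then a definite invariant Hermitian form. Any other embedding has $R_w(F)\le C^2$ by Lemma 2.1(2), because the corresponding ideal embeds in some $\operatorname{End}V_\chi$. We may therefore take $\epsilon=\epsilon_r/\log C^2$. ∎

For a subspace $N$ of a filtered vector space, write $\deg N=\sum_jj\dim\operatorname{gr}^jN$.

**Lemma 4.4.** *Let $\mathfrak s$ be active and let $0\ne N\subsetneq\mathfrak s$ be a subspace. The filtrations in $\check D_{\mathfrak s}$ for which $\deg N\ge0$ form a proper closed subset.*

*Proof.* Closedness follows from semicontinuity. Let $\lambda$ be a cocharacter of the adjoint group splitting one of the filtrations. Then $\deg N$ is the least $\lambda$-weight occurring in a Plücker vector $w$ of $N$. If $\deg N\ge0$ on all of $\check D_{\mathfrak s}$, then the representation generated by $w$ has only non-negative $\lambda$-weights. These sum to zero, so $\lambda$ acts trivially on it. As the group is simple, it fixes $w$. Thus $N$ is an ideal, a contradiction. ∎

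### 4.2. Proof of Proposition 4.2

We may assume $A\neq0$ and that $K/\mathbb Q$ is Galois. By Bogomolov's theorem on homotheties [Bo], some $\sigma\in G_K$ acts on the $2$-adic Tate modules of all conjugates of $A$ by a single scalar $\beta\in1+4\mathbb Z_2$ with $\beta\ne1$. Choose an integer $M$ with
$$\frac{\epsilon M}{ir+1}-r^2>\dim Y. \tag{4.1}$$
Call a simple ideal *mobile* if its support is not stable under $\chi\mapsto\chi^{\beta^j}$ for any $1\le j\le M$. It suffices to show that there are no mobile ideals, because $\beta^{M!}$ topologically generates an open subgroup of $\mathbb Z_2^\times$.

Suppose that there is one for some power $m$ of $2$. The sum $\mathfrak h$ of the mobile ideals is defined over $\mathbb Q$. By Chebotarev, choose an odd prime $p$ away from $S$ which splits completely in $K$, and such that Frobenius acts on $A[m]$ as $\beta$ at every $v\mid p$.

Let $y\in\Sigma$. The group $G_K$ permutes the geometric simple ideals of $\mathfrak g_y$ compatibly with their supports, so it preserves $\mathfrak h_y$. Frobenius at $v\mid p$ permutes those in $\mathfrak h_y$ in orbits of length $>M$. These ideals are the geometric points of the étale algebra $\operatorname{End}_{\mathfrak h_y}(\mathfrak h_y)$, on which $G_K$ acts with finite image. So $\varphi$ also permutes the simple ideals of $\mathsf D_v(\mathfrak h_y)$ in orbits of length $>M$.

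The comparison isomorphism is $A[m]$-equivariant, so $\mathsf D_v(\mathfrak h_y)$ is the sum of the mobile ideals of $\mathfrak g_{\mathrm{dR},y}\otimes\overline K_v$. By Lemmas 3.1 and 4.3, a proportion at least $\epsilon$ of them are active. We can therefore choose a minimal $G_K$-stable ideal $\mathfrak k\subset\mathfrak h_y$ such that the set
$$I=\{(v,\mathfrak s): v\mid p,\ \mathfrak s\text{ a simple ideal of }\mathsf D_v(\mathfrak k)\}$$
has at least $\epsilon\,\#I$ active members. Put $E=\operatorname{End}_{\mathfrak k}(\mathfrak k)$.

For each $v\mid p$, we use Proposition 3.2 to transport everything to the base point of a polydisc containing $y$. We claim that, for some $v$, the point $\Phi(y)$ lies on one of finitely many subvarieties of $\check D$ of codimension $>\dim Y$, chosen independently of $y$. By Proposition 3.2(2), this contradicts the density of $\Sigma$. As in [LV, §6] and [BS, §6], we distinguish cases according to irreducibility.

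**(a) The $E$-module $\mathfrak k$ has no non-zero proper $G_K$-stable submodule.** The socle of the representation $\mathfrak k$ is $E$-stable, so $\mathfrak k$ is semisimple. By purity of the branch locus, $H\otimes\mathbb Z_p$ extends to a smooth model of $Y^+$ outside finitely many places. So the Frobenius traces of $H_y$ at a given good place depend only on the reduction of $y$, and (F2) leaves finitely many possibilities for the representation $\mathfrak k$.

There are finitely many possibilities for $E$, as it is a factor of the geometrically constant algebra $\operatorname{End}_{\mathfrak g}(\mathfrak g)\otimes\mathbb Q_p$. The equivariant $E$-module $\mathfrak k$ is a simple quotient of $E\otimes_{\mathbb Q_p}\mathfrak k$, so it too lies in finitely many isomorphism classes.

Choose a $\varphi$-orbit $O\subset I$ with at least $\epsilon M$ active members. Fix $O$, the polydisc, the class of $\mathfrak k$, and the matching of $O$ with idempotents of $\mathsf D_v(E)$. The filtration on $\bigoplus_{O}\mathfrak s$ is then determined up to a linear automorphism which preserves each summand and commutes with $\varphi$. Such an automorphism is determined by its effect on one summand. Hence the image of $\Phi(y)$ in $\prod_O\check D_{\mathfrak s}$ lies on a fixed subvariety of dimension at most $r^2$, and so of codimension at least $\epsilon M-r^2$.

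**(b) There is a non-zero proper $G_K$-stable $E$-submodule $N\subset\mathfrak k$.** By minimality of $\mathfrak k$, the module $N$ has constant rank. So $\mathsf D_v(N)=\bigoplus N_{\mathfrak s}$ with $0\ne N_{\mathfrak s}\subsetneq\mathfrak s$.

The transfer of $\det N$ to $G_{\mathbb Q}$ is de Rham and pure of weight $0$, so it has finite order. Taking its Hodge–Tate weight gives
$$\sum_{(v,\mathfrak s)\in I}\deg N_{\mathfrak s}=0 .$$
Each term is an integer of absolute value at most $ir$, and the inactive terms vanish. So a proportion at least $1/(ir+1)$ of the active terms are non-negative. Some $\varphi$-orbit $O$ therefore contains at least $\epsilon M/(ir+1)$ active ideals with $\deg N_{\mathfrak s}\ge0$.

The tuple $(N_{\mathfrak s})_{O}$ is $\varphi$-stable, so it is determined by one member and moves in a family of dimension at most $r^2$. By Lemma 4.4, $\Phi(y)$ lies on one of finitely many subvarieties of codimension at least $\epsilon M/(ir+1)-r^2$.

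In both cases the claim follows from (4.1). ∎

## 5. Splitting the direct image

### 5.1. Rigidity of the projective monodromy

**Proposition 5.1.** *After passing to a cover of an admissible family, there are finitely many irreducible local systems on $Y^+$ with the following property. For all $\chi$ in a dense open subset of $\Pi(A)$, every irreducible subquotient of $V_\chi$ is a rank one twist of one of them.*

*Proof.* The algebraic family of Lemma 2.1(1) factors through $\Gamma$, because torsion characters are dense. Pass to a cover on which the semisimplification of its geometric generic member has connected algebraic monodromy group, and on which Section 4 applies. Spreading out gives:

- a connected reductive group $G/\mathbb C$ with a faithful representation $W$;
- a connected finite étale cover $P$ of a dense affine open subset $\Pi^\circ\subset\Pi(A)$;
- an algebraic family of homomorphisms $\rho_x\colon\Gamma\to G$, for $x\in P$, with dense image at the generic point.

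If $x$ lies over $\chi$, then $W\circ\rho_x$ and $V_\chi$ have the same semisimplification.

Let $G_j$ be the simple factors of $G^{\mathrm{ad}}$, and $\rho_{j,x}$ the projections of $\rho_x$. By Jordan's theorem, $\rho_{j,x}$ has dense image exactly when a certain fixed finite index subgroup of $\Gamma$ acts irreducibly on $\operatorname{Lie}G_j$. This condition is open, so we may assume it holds on all of $P$. For $\chi\in\Pi^\circ$ of finite order, the simple ideals acting non-trivially on $V_\chi$ are then, as representations of $\Gamma$, the $\operatorname{Ad}\rho_{j,x}$.

Fix $\gamma\in\Gamma$ and put $t_j(x)=\operatorname{tr}\operatorname{Ad}\rho_{j,x}(\gamma)$. We claim that each $t_j$ is constant. Multiply $\prod_j\operatorname{Nm}_{P/\Pi^\circ}(t-t_j)$ by a non-zero element of $\mathbb C[\Lambda]$, chosen so that the product is regular and vanishes off $\Pi^\circ$. Write the product as a finite sum
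$$\Theta(\chi,t)=\sum_{u\in\Lambda}c_u(t)\chi(u).$$

Suppose that $t_1$ is not constant. Characters of $2$-power order are dense, so we can choose $x$ above such a character $\chi$ so that the $c_u(t_1(x))$ are not all zero, and so that the numbers $\chi(u)^{2^c}$ occurring in the sum are distinct. By Proposition 4.2, the ideal $\operatorname{Ad}\rho_{1,x}$ acts non-trivially on $V_{\chi^{1+2^ck}}$ for every $k$. Hence
$$\Theta(\chi^{1+2^ck},t_1(x))=0\quad\text{for all }k\in\mathbb Z .$$
This contradicts the non-vanishing of a Vandermonde determinant, and proves the claim.

Thus the irreducible representation $\operatorname{Ad}\rho_{j,x}$ is independent of $x$. An isomorphism between two of these normalises $G_j$, and $\operatorname{Out}(G_j)$ is finite. So the projections of the $\rho_x$ to $G^{\mathrm{ad}}$ lie in finitely many conjugacy classes. Two homomorphisms with the same projection differ by a homomorphism to the centre of $G$, which acts by scalars on each irreducible summand of $W$. The proposition follows. ∎

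### 5.2. Proof of Theorem B

We need three facts about a complex abelian variety $A$; see [Sc, Theorems 2.2, 4.1 and 5.1] and also [KW].

- **(S1)** If $\mathcal Q$ is perverse, then $\mathrm H^k(A,\mathcal Q\otimes L_\chi)=0$ for $k\ne0$ and general $\chi$. In particular, $\mathcal Q$ has non-negative Euler characteristic.
- **(S2)** If $\mathcal K$ is a constructible complex, then $\{\chi:\mathrm H^k(A,\mathcal K\otimes L_\chi)\ne0\}$ is a finite union of translates of subgroups $\Pi(A')$, for quotients $A'$ of $A$.
- **(S3)** If $\mathcal Q$ is simple and of geometric origin, then there are a torsion character $\chi_0$ and a quotient $\kappa\colon A\to A/B$ by an abelian subvariety such that $\mathcal Q\otimes L_{\chi_0}=\kappa^*\mathcal Q'[\dim B]$, where $\mathcal Q'$ has positive Euler characteristic.

Put $n=\dim Y$. By the decomposition theorem [BBD], $\mathrm R(f,\pi)_*\mathbb C$ is a sum of shifts of simple perverse sheaves, which we call *constituents*. A constituent is *split* if it has the form $d_a^*\mathcal Q\otimes U[n]$ with $U$ a local system on $Y^+$. In view of Proposition 2.3, Theorem B follows from the next statement.

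**Theorem 5.2.** *After passing to a cover of an admissible family, all constituents are split.*

*Proof.* On a Galois cover, the simple summands of the pullback of a constituent $\mathcal P$ are conjugate to one another. So it suffices to find one split summand of $\mathcal P$ on some cover, and we may replace $\mathcal P$ by a summand whenever we pass to a cover. Since $\pi$ is smooth, $\mathcal P$ is locally acyclic over $Y$, and its restrictions $\mathcal P_y[-n]$ are perverse.

*Step 1: reduction to positive Euler characteristic.* Apply (S3) to a simple summand of $\mathcal P_y[-n]$. By proper base change,
$$\mathcal P'={}^p\mathcal H^{-\dim B}\,\mathrm R\kappa_*(\mathcal P\otimes L_{\chi_0})$$
is non-zero, and its fibres have positive Euler characteristic. The adjunction map $\kappa^*\mathcal P'[\dim B]\to\mathcal P\otimes L_{\chi_0}$ is injective [BBD, 4.2.6], hence an isomorphism.

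If $\chi_0$ has order $e$, then $\mathcal P'$ is a constituent for the composite $X_e\to X\to A/B$. This family is admissible, since its torsion twists are sums of torsion twists of the original family. If $\mathcal P'$ is split, then so is $\mathcal P$, once we pass to a cover on which the map $Y^+\to A/B$ lifts to $A$. We may thus assume that $\mathcal P_y[-n]$ has positive Euler characteristic.

*Step 2: finding the translation.* By (S1), for general $\chi$ we have
$$\mathrm R\,\mathrm{pr}_{Y*}(\mathcal P\otimes L_\chi)=W_\chi[n],$$
where $W_\chi$ is a non-zero summand of some $V^i_\chi$. By Proposition 5.1, it contains $U\otimes\xi^{-1}$, with $U$ taken from a finite list and $\xi$ of rank one.

Let $J$ be the Albanese variety of a smooth compactification of $Y^+$. By Lemma 2.1(3), $\xi$ takes only finitely many values on boundary loops, so it lies in finitely many cosets of $\Pi(J)$. After enlarging the list, we may take $\xi\in\Pi(J)$. Hence, for some $U$, the set
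$$\{(\chi,\xi):\mathrm H^{-n}(A\times Y,\mathcal P\otimes U^\vee\otimes L_\chi\otimes L_\xi)\ne0\}\subset\Pi(A\times J)$$
dominates $\Pi(A)$. Its general fibre is finite, because the cohomology group is then $\operatorname{Hom}(U\otimes\xi^{-1},W_\chi)$.

Apply (S2) to the direct image of $\mathcal P\otimes U^\vee$ on $A\times J$. The set above contains a translate of $\Pi(A')$, where $A'$ is a quotient of $A\times J$ and $A\to A'$ is an isogeny. This translate contains a point $(1,\xi_1)$, and after twisting $U$ we may assume $\xi_1=1$. Pass to a cover on which $Y^+\to A'$ lifts to a map $-a\colon Y^+\to A$. Then
$$\mathrm H^{-n}\big(A,\mathrm Rd_{a*}(\mathcal P\otimes U^\vee)\otimes L_\chi\big)\ne0\quad\text{for all }\chi\in\Pi(A).$$

*Step 3: conclusion.* By (S1), the perverse sheaf ${}^p\mathcal H^{-n}\mathrm Rd_{a*}(\mathcal P\otimes U^\vee)$ is non-zero. Let $\mathcal Q$ be a simple subobject. Since $d_a$ is smooth with connected fibres of dimension $n$, adjunction gives a non-zero map $d_a^*\mathcal Q\otimes U[n]\to\mathcal P$. Both sides are semisimple, and the simple summands of the source are split. So $\mathcal P$ has a split summand. ∎

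We normalise the maps $a$ to vanish at a point $y_1\in Y(\overline{\mathbb Q})$. They then factor through homomorphisms from the Albanese variety, and so are defined over $\overline{\mathbb Q}$.

**Lemma 5.3.** *If the fibres of $(f,\pi)$ have dimension at most one, then each $U$ in Theorem 5.2 has finite monodromy.*

*Proof.* Take a general algebraic point $z$ in the support of $\mathcal Q$, and pull $X$ back along $y\mapsto(z+a(y),y)$. This exhibits $U$ as a summand of the cohomology of a proper family of dimension at most one. So either $U$ has finite monodromy, or it is a summand of $\mathrm R^1$ of an abelian scheme over a dense open subset of $Y$.

In the second case, take the isogeny factor cut out by the conjugates of $U$. Its local system extends to $Y^+$, so it extends to an abelian scheme on $Y^+$ [Gr]. By (F1) and the density of $\Sigma$, this abelian scheme is isotrivial, so its monodromy is finite. ∎

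## 6. Irregular surfaces

### 6.1. Reduction to families

The bound on $b_2$ bounds all the numerical invariants of the surfaces in Theorem A. Their canonical models are embedded over $K$ by $5K_X$. In the elliptic case, their Weierstrass models are embedded by three times the section plus a bounded multiple of $K_X$. In either case we obtain $K$-points on finitely many Hilbert schemes. Let $\mathcal M$ be Gieseker's coarse moduli space of canonical models with the relevant invariants [Gi].

**Lemma 6.1.** *The surfaces in Theorem A(1) give an integral subset of $\mathcal M$. Each point of $\mathcal M$ accounts for only finitely many of them.*

*Proof.* Enlarge $S$ so that $\mathcal O_{K,S}$ is principal. All fibres of a smooth proper model are minimal of general type, since $(-1)$-curves deform [KU, §9]. In every characteristic, $\mathrm H^1(\omega^{5k})=0$ for $k\ge1$, and $\omega^5$ embeds the canonical model [Ek]. So the relative canonical model is an $\mathcal O_{K,S}$-point of the Hilbert scheme $\mathcal H$ of $5$-canonical models. Its image in $\mathcal M$ is therefore integral.

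After enlarging $S$, the Isom scheme over $\mathcal H\times\mathcal H$ is finite and unramified. So two of our surfaces which are isomorphic over $\overline K$ are isomorphic over an extension of bounded degree unramified outside $S$. The second claim follows from Hermite–Minkowski and the finiteness of automorphism groups. ∎

Suppose that Theorem A fails. Then there are infinitely many geometric isomorphism classes. Choose one Hilbert point for each, and take a positive-dimensional component of their Zariski closure. Spreading out the minimal resolution of its generic fibre gives a family contradicting the following proposition.

**Proposition 6.2.** *Let $X\to Y$ be a smooth projective family of minimal irregular surfaces, either of general type or of Kodaira dimension one with a section. Suppose that $X_y$ has good reduction outside $S$ for all $y$ in a Zariski-dense set $\Sigma\subset Y(K)$. Then the fibres over a dense open subset of $Y$ are geometrically isomorphic.*

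The rest of this section proves Proposition 6.2.

### 6.2. Descent to an abelian variety

We first make the Albanese variety constant. The Albanese varieties of the $X_y$, for $y\in\Sigma$, have good reduction. By (F1), the Albanese scheme is isotrivial. It becomes $A\times Y$ on the cover trivialising its $3$-torsion, and the preimage of $\Sigma$ there is defined over a single number field.

After shrinking $Y$, a multisection of degree $e$ gives a finite étale map from the Albanese torsor to $A\times Y$, equivariant for $[e]$. The preimage of zero is an $A[e]$-torsor over $Y$. Its fibres over $\Sigma$ are unramified at each place $u\notin S$ prime to $e$. Indeed, $X_y$ has a $K_u^{\mathrm{nr}}$-point, and $A(K_u^{\mathrm{nr}})$ is $e$-divisible and contains $A[e]$. Replacing $Y$ by a component of this torsor, we obtain $f\colon X\to A$ such that every $f_y$ is an Albanese map.

By Proposition 2.3, Theorem 5.2 and Lemma 5.3, we may now assume that every constituent has the form $d_a^*\mathcal Q[n]$. Pushing forward to $Y$ shows that
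$$\text{each local system }\mathrm R^i\pi_*\mathbb C\text{ is constant.}\tag{6.1}$$

The intersection complex of the image of $(f,\pi)$ is a constituent. After translating $f$, we may therefore assume that this image is $Z\times Y$. Let $\Omega\subset Z^{\mathrm{sm}}\times Y$ be the open set over which $X\to Z\times Y$ is smooth. It meets every $Z\times\{y\}$. On $\Omega$ we have a graded ring of variations of Hodge structure
$$\mathbb H=\bigoplus_k\mathrm R^k(f,\pi)_*\mathbb Z .$$

**Lemma 6.3.** *A surface of the kind in Proposition 6.2, with Albanese image $Z$, is determined by the restriction of its ring $\mathbb H$ to any dense open subset of $Z$.*

*Proof.* If $\dim Z=2$, the ring $\mathbb H^0$ determines the function field. If $\dim Z=1$, the Albanese fibres are connected, and $\mathbb H$ determines the principally polarised Jacobian of the generic fibre over $\mathbb C(Z)$ [D1, 4.4.3]. This determines the generic fibre. In genus one this is because there is a section, and in higher genus it is Torelli's theorem in the form [Se]. Finally, birational minimal surfaces of non-negative Kodaira dimension are isomorphic. ∎

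Write $\mathbb H_{\mathbb C}=\bigoplus_{j=1}^k\mathcal L_j$ as a sum of irreducible complex variations [D2]. Their intersection complexes are constituents. So $\mathcal L_j\cong d_{a_j}^*L_j$ where both sides are defined, with $L_j$ the restriction of $\mathcal L_j$ to $Z^\circ=\Omega_{y_1}$, and we have $Z+a_j(y)=Z$. This isomorphism respects Hodge structures, since these are unique up to shift on an irreducible local system [D2, 1.13] and agree over $y_1$.

By (F3), the closure of the image of $(a_j)\colon Y\to A^k$ is an abelian subvariety. Let $T$ be its finite étale cover corresponding to the image of $\pi_1(Y)$. We obtain a dominant map $a\colon Y\to T$ which is surjective on fundamental groups. Writing $(t_j)$ for the image of $t\in T$ in $A^k$, put
$$\Omega_T=\{(z,t)\in Z\times T: z-t_j\in Z^\circ\text{ for all }j\}.$$
Shrink $\Omega$ by intersecting it with the preimage of $\Omega_T$. It still meets every $Z\times\{y\}$.

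**Lemma 6.4.** *The ring $\mathbb H$ is the pullback of a ring $\mathbb H_T$ of integral variations on $\Omega_T$. In particular, the isomorphism class of $X_y$ depends only on $a(y)$.*

*Proof.* The complex variation descends by construction. To descend the lattice and the product, it suffices to show that $\pi_1(\Omega)\to\pi_1(\Omega_T)$ is surjective. The map $\Omega_T\to T$ is smooth and surjective with connected fibres. So $\pi_1(\Omega_T)$ is an extension of $\pi_1(T)$ by the image of the fundamental group of a general fibre [No, Lemma 1.5]. The group $\pi_1(\Omega)$ surjects onto $\pi_1(Y)$ and hence onto $\pi_1(T)$, and $\Omega_y$ is a dense open subset of the fibre over $a(y)$. This proves surjectivity. The last claim follows from Lemma 6.3. ∎

### 6.3. Elliptic surfaces

If the $X_y$ are products, then $f_y$ is an embedding and $X_y\cong Z$. Otherwise $f_y$ is the elliptic fibration, and $Z$ is a curve of positive genus. If its genus is at least two, then its stabiliser in $A$ is finite and every $a_j$ vanishes.

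If its genus is one, note that $\mathbb H^0$ and $\mathbb H^2$ are constant, and that $\mathbb H^1_{\mathbb C}$ is either irreducible or of the form $\mathcal L\oplus\mathcal L^\vee$. So all the $a_j$ can be taken equal, and after translating $f$ they vanish. In both cases $T=0$, and Lemma 6.4 proves Proposition 6.2 in Kodaira dimension one.

### 6.4. Surfaces of general type

Let $\mu\colon Y\to\mathcal M$ be the moduli map, and let $T^\circ$ be the closure of the image of $(a,\mu)$ in $T\times\mathcal M$.

We use the following fact twice. Suppose that a punctured curve maps to $Y$ and that $\mu$ extends across the puncture. Then, after finite base change, the family extends to a smooth proper holomorphic family of minimal surfaces. Indeed, the canonical models extend, and their rational double points can be resolved simultaneously [Ar].

**Lemma 6.5.** *The projection $T^\circ\to T$ is an open immersion whose complement has codimension at least two.*

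*Proof.* Let $(t,x)\in T^\circ$, and approach it along a punctured disc $\Delta^*\to Y$. We obtain a smooth family $X'\to\Delta$ whose central fibre has moduli point $x$. The map $f$ extends to $X'$, because meromorphic maps from manifolds to abelian varieties are holomorphic. On $X'_0$ it is an Albanese map. Its image is all of $Z$, since the dimension of the image is determined by the pullback map on cohomology.

Consider the open subset of $Z\times\Delta$ which maps to $\Omega_T$ and over which $X'$ is smooth. It meets $Z\times\{0\}$. On it, the relative cohomology ring of $X'$ agrees with the pullback of $\mathbb H_T$ away from the central fibre, and hence everywhere by continuity. By Lemma 6.3, $t$ determines $x$.

Thus $T^\circ\to T$ is injective and dominant, and so it is an open immersion by Zariski's main theorem. By Lemma 6.1, the dense set $(a,\mu)(\Sigma)$ is integral in $T^\circ$. A prime divisor in $T\setminus T^\circ$ would be the preimage of an ample divisor in a non-zero quotient of $T$, which contradicts (F4). ∎

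**Lemma 6.6.** *Let $g\colon V\to C$ be a smooth proper family of minimal surfaces of general type over a smooth projective curve. If the variations $\mathrm R^ig_*\mathbb Q$ are constant, then the family is isotrivial.*

*Proof.* Put $\mathcal E=\Omega^1_{V/C}$ and $\omega=c_1(\mathcal E)$. The Hodge bundles are trivial, so $\chi(\mathcal O_V)=\chi(\mathcal O_C)\chi(\mathcal O_F)$ for a fibre $F$. On the other hand, Riemann–Roch and Noether's formula give
$$24\chi(\mathcal O_V)=-(\omega+K_C)\big(c_2(\mathcal E)+\omega K_C\big)=-\omega\,c_2(\mathcal E)+24\chi(\mathcal O_C)\chi(\mathcal O_F).$$
Hence $\omega\,c_2(\mathcal E)=0$.

Suppose that the family is not isotrivial. Then the direct image of the fifth power of the relative canonical bundle is ample [Ko, EV]. So $\omega$ is pulled back from an ample class on the relative canonical model, and is nef with $\omega^3>0$.

The cotangent bundle of $F$ is semistable with respect to $K_F$ [En]. So on a smooth projective modification of $V$, the bundle $\mathcal E$ is semistable for the pair of nef classes $(F,\omega)$. Bogomolov's inequality for such a pair [La, Theorem 3.2] states that
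$$\big(4c_2(\mathcal E)-\omega^2\big)\,\omega\ge0 .$$
This gives $\omega^3\le0$, a contradiction. ∎

Suppose finally that $\mu$ is not constant. By Lemma 6.5, a general complete intersection curve $C\subset T$ lies in $T^\circ$, and it maps non-constantly to $\mathcal M$. After replacing $C$ by a finite cover, a dense open subset of it lifts to $Y$, and the family extends smoothly over all of $C$. By (6.1) and the theorem of the fixed part, its variations of Hodge structure are constant. This contradicts Lemma 6.6, and completes the proofs of Proposition 6.2 and Theorem A. ∎
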